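# Bridge number and tunnel number are NP-hard, and plat equivalence is PSPACE-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bridge number and the tunnel number of a knot in $S^3$ are NP-hard to compute, even approximately and even for hyperbolic knots. The same holds for the Heegaard genus of closed hyperbolic 3-manifolds. We also prove that it is PSPACE-hard to decide whether two bridge positions of a knot, or two Heegaard splittings of its exterior, are equivalent. The proofs use Bachman's idea that a complicated gluing creates a barrier surface, on which every low genus Heegaard splitting induces a transverse orientation.

## 1. Introduction

The *bridge number* $b(K)$ is the least number of maxima of a Morse embedding of the knot $K$ in $\mathbb R^3$. The *tunnel number* $t(K)$ is one less than the Heegaard genus of its exterior.

### Previous results

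Bachman, Derby-Talbot and Sedgwick [BDS] proved that Heegaard genus is NP-hard. Their manifolds are closed and glued along essential tori, so they are neither knot exteriors nor hyperbolic. Their reduction has an additive gap of one.

NP-hardness is also known for knot genus in arbitrary 3-manifolds [AHT], and for the Thurston complexity [La], unlinking number [KT, MRST] and crossing number [MSS] of links with many components. For knots in $S^3$, it is hard to minimize the number of Reidemeister moves [MRST] and to count colorings [KS].

Deciding whether two plats are equivalent is the Hilden double coset problem, which goes back to Birman [Bi] and Hilden. An algorithm is proposed in [HDC].

I know of no earlier hardness result for this problem, for bridge number or tunnel number of knots, or for the Heegaard genus of hyperbolic manifolds.

### New results

Let $G$ be a loopless multigraph with vertices $1,\dots,n$, where $n\ge3$, and with $m\ge1$ edges. For a *signing* $\sigma\in\{+,-\}^n$, call an edge *uncut* if its ends have the same sign. Put
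$$\Phi(\sigma)=m+\#\{\text{uncut edges}\},\qquad \Phi(G)=\min_\sigma\Phi(\sigma)=2m-\operatorname{maxcut}(G),$$
and let $h=2m+3n+1$.

**Theorem 1.** From $G$ one can construct in polynomial time a diagram of a hyperbolic knot $K\subset S^3$ with
$$h\,\Phi(G)\le t(K)<b(K)<h\,(\Phi(G)+1).$$

**Corollary 2.** Each of the following is NP-hard to compute, and even to approximate within a factor $1.01$:

1. the bridge number of a hyperbolic knot in $S^3$, given by a diagram;
2. the tunnel number of such a knot;
3. the Heegaard genus of a closed orientable hyperbolic 3-manifold, given by a triangulation.

A *bridge position* is a Morse embedding with all maxima above all minima. A *bridge isotopy* is an isotopy through bridge positions. Two plats are bridge isotopic exactly when their braids lie in the same double coset of the Hilden subgroup [Bi, Ho]. As input, a bridge position is a braid word, and a Heegaard splitting is a triangulation with the splitting surface as a subcomplex.

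**Theorem 3.** The following problems are PSPACE-hard under polynomial-time many-one reductions.

1. Given two plats on the same number of strands, representing the same hyperbolic knot, are they bridge isotopic?
2. Given two Heegaard splittings of equal genus of a hyperbolic knot exterior, does a homeomorphism carry one to the other?
3. Given such a splitting and an integer $\ell$, is it obtained by stabilizing a splitting of genus at most $\ell$?

We make no claim about membership in NP or PSPACE.

### Sources of the method

Bachman [Ba] showed that a complicated gluing surface is a barrier to low genus splittings, and that reversing its induced orientation forces high genus. In [BDS] such orientations serve as truth values. We put one barrier, a punctured sphere, at each vertex of $G$.

We detect its orientation with a version of Johnson's spanning sweepouts [Jo] and a curve count in the style of Hartshorn [Ha]. The main new step is an inequality from twisted homology, which bounds the genus below in terms of all the orientations at once (Proposition 10).

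### Quoted results

Besides standard 3-manifold topology, including hyperbolization and the 6-theorem, we use the following.

**(R1)** [JM] Let $\mu\ge3$ and let $\nu$ be even. Consider a $2\mu$-plat with $\nu-1$ rows. Odd rows twist the strand pairs $(2,3),\dots,(2\mu-2,2\mu-1)$, and even rows twist $(1,2),\dots,(2\mu-1,2\mu)$. Suppose every twist region has at least three half twists. Then the two disc sets of the bridge sphere are at distance $\lceil \nu/(2(\mu-2))\rceil$ in its curve graph.

**(R2)** [MM, Lemma 2.1] In the curve graph of a sphere with at least five punctures, $d(\alpha,\beta)\le 2i(\alpha,\beta)+1$.

**(R3)** [FP, Theorem 1.1] Let $X$ be a one-cusped orientable hyperbolic 3-manifold, and let $g\ge1$. Suppose that on an embedded cusp a slope has length greater than $2\pi(2g-1)$, and every slope meeting it once has length greater than $6(2g-3)$. Then every genus $g$ Heegaard surface of that Dehn filling is isotopic to a Heegaard surface of $X$. This is used only for Corollary 2(3). For the min-max theorem assumed in [FP], see [KLS].

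**(R4)** [Hå] For every $\varepsilon>0$, it is NP-hard to approximate the value of the maximum cut within a factor $16/17+\varepsilon$.

**(R5)** [CDEHW, §2] A *monotone NAE formula* is a set of triples of distinct Boolean variables, called clauses. An assignment satisfies it if no clause is constant. It is PSPACE-complete to decide whether two given satisfying assignments are joined by single-variable flips through satisfying assignments.

## 2. The knot

Put
$$g_0=3h(m+1),\qquad d_0=30(g_0+1),\qquad k_v=(h+1)\deg(v)+2.$$

### Strands

Replace each edge of $G$ by a *bundle* of $2h+2$ strands. Add two more strands between $v$ and $v+1$ for every $v$ modulo $n$. Now $2k_v$ strands end at $v$.

Take half-planes $\Pi_1,\dots,\Pi_n$ in cyclic order around the $z$-axis. Give each strand its own point on the axis, with the points of each bundle consecutive. In $\Pi_v$ draw a box, and join one side of it by disjoint arcs to the $2k_v$ points of the strands at $v$. Thicken the box to a ball $B_v$.

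### Tangles

Let $\mu=k_v+1$ and $\nu=2\mu d_0+8\mu^2+2$. Reading inward from the $2k_v$ endpoints, the tangle in $B_v$ consists of:

- one cup, which creates two further strands at one side;
- a stretch of $2\mu$ straight strands;
- a braid as in (R1), with each twist number equal to $3$ or $4$;
- $\mu$ side-by-side caps.

Two consecutive rows with a single twist number $3$ realize any prescribed adjacent transposition. So the braid can realize any permutation, and the tangle can realize any pairing of its endpoints without closed components.

The multigraph of strands is connected and has even degrees. Choose the pairings given by an Euler circuit. The result is a knot $K$, and a diagram of it is computable in polynomial time. Let $E$ be its exterior.

### Morse positions

Each signing $\sigma$ gives a position $K_\sigma$ of $K$, obtained by isotopies along the half-planes.

- If $\sigma_v=+$, put the box above all the axis points, with its endpoints facing down.
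- If $\sigma_v=-$, put it below them, rotated through $\pi$ in $\Pi_v$.

Make the arcs from the axis to the boxes monotone, and smooth the corners.

There are $k_v+2$ critical points in $B_v$. Outside the balls, a strand has one critical point if its ends have equal signs, and none otherwise. Since $\sum k_v=(2h+2)m+2n$, the number $b_\sigma$ of maxima of $K_\sigma$ satisfies
$$b_\sigma\le (h+1)\Phi(\sigma)+3n<h(\Phi(\sigma)+1)\le g_0. \tag{1}$$
Here we used $\Phi(\sigma)\le 2m$.

### Blocks

Put $N_v=E\cap B_v$ and $P_v=E\cap\partial B_v$. Let $Y$ be the closure of $E\setminus\bigcup N_v$. We omit $v$ when it is fixed.

Take nested spheres in $B_v$ that enclose the braid and the caps, each crossing the straight stretch in a flat disc. They give a decomposition
$$N=I\cup(\Sigma\times[0,1])\cup C.$$
Here $\Sigma$ is a sphere with $2k+2$ holes, and we write $\Sigma_s=\Sigma\times\{s\}$.

The inner piece $I$, next to $\Sigma_0$, is the exterior of a trivial tangle of $k+1$ arcs. The outer piece $C$ is $P\times[0,1]$ with one 1-handle attached, coming from the cup. In particular $\pi_1C=\pi_1P*\mathbb Z$.

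A curve in $\Sigma$ is *trivial* if it bounds a disc, and *essential* if it is neither trivial nor peripheral. Peripheral curves are meridians, so they are not null-homotopic in $E$.

Let $\mathcal D_0$ and $\mathcal D_1$ be the sets of essential curves that bound discs in $I$ and $C$ respectively. Closing the tangle with $k$ more cups gives the plat of (R1), so
$$d(\mathcal D_0,\mathcal D_1)\ge d_0. \tag{2}$$

**Lemma 4.** $Y$ is a handlebody, and each $P_v$ is incompressible in $Y$.

*Proof.* $Y$ is the exterior of the graph obtained by shrinking the balls to vertices. Expand the vertex $v$ to a vertical segment in $\Pi_v$ on the unit cylinder, so that each strand becomes a horizontal V through the axis. Let $\Omega$ be the rectangle in the cylinder that runs from the first segment, through the others in order, to the last.

For each $v<n$, push one strand between $v$ and $v+1$ horizontally into $\Omega$. These strands and the segments form a tree onto which $\Omega$ collapses. Thus $Y$ is the exterior of the union of $\Omega$ and the remaining strands.

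Each remaining strand cobounds a horizontal sector with an arc of $\Omega$, and the sectors lie at different heights. So $Y$ is the exterior of a trivial tangle in a ball, which is a handlebody.

A compressing disc for $P_v$ in $Y$ would separate the ball $S^3\setminus\operatorname{int}B_v$, with strand ends on both sides. But the strands together with the other balls form a connected set, because of the added cycle. ∎

## 3. The blocks are barriers

Call a surface $S$ *generic at $v$* if the following hold.

- The coordinate $s$ has finitely many critical points on $S\cap(\Sigma\times[0,1])$. Each critical level contains either at most two nondegenerate critical points or one birth-death point.
- For $i=0,1$, the surface $S$ misses some compressing disc $D_i$ for $\Sigma_i$, where $D_0\subset I$ and $D_1\subset C$.

A single surface can be made generic by an isotopy supported in $\operatorname{int}N$. To get the second condition, shrink the two discs into small balls missing $S$, and apply the inverse isotopy to $S$.

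**Lemma 5.** Let $S$ be generic at $v$. Suppose that either

- $S$ is a properly embedded disc in $N$ with boundary in $\operatorname{int}P$, or
- $S$ is a closed connected surface of genus at most $g_0$ in $\operatorname{int}E$, and $P$ is $\pi_1$-injective in $E$.

Then for some regular value $s\in(0,1)$, no curve of $S\cap\Sigma_s$ is essential in $\Sigma_s$.

*Proof.* We first prove:

$(*)$ If a regular level contains no intersection curve in $\mathcal D_0\cup\mathcal D_1$, then each of its intersection curves that bounds a disc in $S$ is trivial in $\Sigma$.

Otherwise take a counterexample $\gamma$ that is innermost in $S$. It is not a meridian, so it is essential in $\Sigma_s$. All intersection curves inside its disc are trivial in $\Sigma_s$. Hence $\gamma$ is null-homotopic on one side of $\Sigma_s$.

If this is the inner side, Dehn's lemma gives $\gamma\in\mathcal D_0$. If it is the outer side, then $\gamma$ is null-homotopic in $(\Sigma\times[s,1])\cup C$. This is immediate when $S\subset N$, and follows from the injectivity of $\pi_1P$ otherwise. So $\gamma\in\mathcal D_1$. This proves $(*)$.

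Suppose now that the lemma fails. Choose regular values $s_1<\dots<s_r$ with at most one critical value between consecutive ones. Take $s_1$ so near $0$ that its curves miss $\partial D_0$ after projection to $\Sigma$. Similarly take $s_r$ so near $1$ that its curves miss $\partial D_1$.

Let $\mathcal A_j\ne\emptyset$ be the set of essential isotopy classes in $S\cap\Sigma_{s_j}$. Put $\mathcal A_0=\{\partial D_0\}$ and $\mathcal A_{r+1}=\{\partial D_1\}$.

Passing a critical level changes the curves by at most two band moves, apart from trivial circles and isotopy. An old curve, pushed to a side on which at most two band ends are attached, meets the new curves at most four times. By (R2), each $\mathcal A_j\cup\mathcal A_{j+1}$ has diameter at most $9$.

Let $q$ be the first index for which $\mathcal A_q$ meets $\mathcal D_1$. Let $p\le q$ be the last index up to $q$ for which $\mathcal A_p$ meets $\mathcal D_0$. By (2), $q-p\ge3$. Put $a=p+1$ and $b=q-1$. Then $(*)$ applies to the levels $s_a,\dots,s_b$.

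The function $\delta=d(\,\cdot\,,\mathcal D_0)$ is at most $9$ on $\mathcal A_a$ and at least $d_0-9>27g_0+18$ on $\mathcal A_b$. It changes by at most $9$ from one level to the next. So, on curves of the intermediate levels, it takes a value in each interval $[9i+1,9i+9]$ with $1\le i\le 3g_0+1$.

We obtain $3g_0+1$ disjoint curves in $S$ whose classes in $\Sigma$ are distinct and lie outside $\mathcal A_a\cup\mathcal A_b$. By $(*)$, none bounds a disc in $S$. Therefore $S$ is closed, and two of them, $\gamma$ and $\gamma'$, cobound an annulus $A\subset S$.

Let $A'$ be the component of $A\cap(\Sigma\times[s_a,s_b])$ containing $\gamma$. Exactly one other boundary curve $\gamma''$ of $A'$ is parallel to the core of $A$. The rest lie in the two end levels and bound discs in $A$, so they are trivial in $\Sigma$ by $(*)$.

Projecting the planar surface $A'$ to $\Sigma$ shows that $\gamma$ and $\gamma''$ are homotopic there. But $\gamma''$ either equals $\gamma'$ or lies in an end level. Both cases contradict the choice of $\gamma$. ∎

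**Lemma 6.** Each $P_v$ is $\pi_1$-injective in $E$.

*Proof.* By Lemma 4, the loop theorem and van Kampen's theorem, it suffices to show that each $P$ is incompressible in $N$.

Make a compressing disc $S$ generic, and take a level $\Sigma_s$ from Lemma 5. The curves of $S\cap\Sigma_s$ are null-homotopic in $E$, so they are all trivial in $\Sigma_s$. Thus $\partial S$ is null-homotopic in $(\Sigma\times[s,1])\cup C$. This contradicts $\pi_1C=\pi_1P*\mathbb Z$. ∎

**Lemma 7.** $E$ contains no essential torus.

*Proof.* Let $T$ be one. Apply Lemma 5 in every block, and let $\Sigma^*$ be the union of the levels obtained. By Lemma 4, $\Sigma^*$ cuts $E$ into handlebodies.

Since $T$ is incompressible and $E$ is irreducible, an isotopy removes the intersection curves that are trivial in $\Sigma^*$. The remaining curves are meridians. At least one remains, since a free group does not contain $\mathbb Z^2$.

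Extend the levels to spheres in $S^3$, and surger $T$ along an innermost disc meeting $K$ once. The result is a sphere $S$ meeting $K$ twice. Both complementary arcs are knotted, because $T$ is neither compressible nor boundary parallel.

If $S$ still meets $\Sigma^*$, surger again along an innermost once-punctured disc. This splits one summand of $K$ into two, at least one of which is nontrivial. Keep the sphere bounding a nontrivial one. Eventually $S$ misses $\Sigma^*$ and still has knotted arcs on both sides.

The sphere $S$ cannot separate two level spheres, since the added cycle would then meet it at least four times. So it bounds a ball missing all of them. The exterior of the knotted arc in that ball has a group that contains $\mathbb Z^2$ and injects into $\pi_1E$. But this exterior lies in one of the handlebodies, a contradiction. ∎

## 4. The labels of a Heegaard splitting

Fix a spine $Z\subset\operatorname{int}\Sigma$ lying in the flat disc. In the block $N_v$ put
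$$\Sigma_v^{\rm in}=\Sigma_{1/3},\quad \Sigma_v^{\rm out}=\Sigma_{2/3},\quad Z_v^{\rm in}=Z\times\{1/3\},\quad Z_v^{\rm out}=Z\times\{2/3\}.$$
A continuous function $f:E\to\mathbb R$ has

- *sign $+$ at $v$* if $\min f(Z_v^{\rm in})>\max f(Z_v^{\rm out})$;
- *sign $-$ at $v$* if $\max f(Z_v^{\rm in})<\min f(Z_v^{\rm out})$.

It may have neither sign.

Let $H$ be a Heegaard surface of $E$. A *collar function* for $H$ is given by a product $H\times[0,1]\subset\operatorname{int}E$ whose levels are isotopic to $H$. The function is the projection to $[0,1]$ on the product, is $0$ on the complementary piece containing $\partial E$, and is $1$ on the other piece.

Define $\operatorname{Lab}(H)$ to be the set of signings $\sigma$ for which some collar function has sign $\sigma_v$ at every $v$. It depends only on the isotopy class of $H$.

A *sweepout* for $H$ is a function $F:E\to[0,1]$ such that $F^{-1}(0)\supset\partial E$ and $F^{-1}(1)$ are spines of the two sides, and $F$ is the projection on the remaining product $H\times(0,1)$.

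Every collar function is a nondecreasing function of a sweepout, and that sweepout inherits its signs. Conversely, truncating a sweepout near $0$ and $1$ and rescaling gives a collar function that inherits its signs.

Let $\mathcal G_v$ be the group of diffeomorphisms of $E$ obtained by isotopies supported in $N_v$.

**Lemma 8.** If $F$ is a sweepout of genus at most $g_0$, then $F\circ\psi$ has a sign at $v$ for some $\psi\in\mathcal G_v$.

*Proof.* We may freely precompose $F$ with elements of $\mathcal G_v$. We make three adjustments.

First take disjoint compressing discs $D_0,D_0'\subset I$ and $D_1,D_1'\subset C$; parallel copies will do. Choose two small balls in $\operatorname{int}N$ with disjoint images under $F$. An isotopy moves $D_0\cup D_1$ into one ball and $D_0'\cup D_1'$ into the other. So we may assume that every level $H_\theta=F^{-1}(\theta)$ misses one of these two pairs.

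Second, by general position, we may assume that $F(Z\times\{1/2\})\subset(\varepsilon,1-\varepsilon)$ for some $\varepsilon>0$.

Third, by a small perturbation, we make the functions $s|_{H_\theta}$ for $\theta\in[\varepsilon,1-\varepsilon]$ a generic one-parameter family in the sense of Cerf, as in [RS]. Every such $H_\theta$ is then generic at $v$.

Let $U_+$ be the set of $\theta\in(0,1)$ for which $F>\theta$ on an isotopic copy of $Z$ in some level $\Sigma_s$ with $0<s<1$. Define $U_-$ in the same way with $F<\theta$. These sets are open, and they contain $(0,\varepsilon]$ and $[1-\varepsilon,1)$ respectively.

For any other $\theta$, Lemmas 5 and 6 give a level that meets $H_\theta$ only in trivial and peripheral curves. The complement of these curves contains an isotopic copy of $Z$. As $Z$ is connected, $\theta\in U_+\cup U_-$.

Since $(0,1)$ is connected, some $\theta$ lies in both sets. By openness, the two copies of $Z$ can be taken in different levels. Some $\psi\in\mathcal G_v$ carries $Z^{\rm in}_v$ to the inner copy and $Z^{\rm out}_v$ to the outer copy. ∎

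Call two signings *adjacent* if they differ at exactly one vertex.

**Proposition 9.**

1. If $g(H)\le g_0$, then $\operatorname{Lab}(H)$ is nonempty and connected under adjacency.
2. If $H'$ is a stabilization of $H$, then $\operatorname{Lab}(H)\subset\operatorname{Lab}(H')$.

*Proof.* (1) For a sweepout $F$, let $\Lambda_v(F)$ be the set of signs at $v$ of the functions $F\circ\psi$ with $\psi\in\mathcal G_v$. It is nonempty by Lemma 8. The blocks are disjoint, so the nonempty subcube $\Lambda(F)=\prod_v\Lambda_v(F)$ lies in $\operatorname{Lab}(H)$.

Let collar functions $f_0,f_1$ realize $\sigma,\tau\in\operatorname{Lab}(H)$. By uniqueness of collars, there is an ambient isotopy $\phi_x$, $x\in[0,1]$, with $f_1=f_0\circ\phi_1$. Write $f_0$ as a nondecreasing function of a sweepout $F$, and put $F_x=F\circ\phi_x$. Then $\sigma\in\Lambda(F_0)$ and $\tau\in\Lambda(F_1)$.

Having a given sign is an open condition, so $\Lambda(F_x)\subset\Lambda(F_{x'})$ for all $x'$ near $x$. Subcubes are connected. Hence the component of $\operatorname{Lab}(H)$ containing $\Lambda(F_x)$ is locally constant in $x$, and therefore constant.

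(2) Given a collar function, choose a vertical arc crossing its product and missing all the graphs $Z_v^{\rm in}$ and $Z_v^{\rm out}$. In a thin ball around this arc, replace the parallel level discs by parallel unknotted once-punctured tori. This gives a collar function for the stabilization with the same values on the graphs. ∎

## 5. Labels bound the genus

**Proposition 10.** If $\sigma\in\operatorname{Lab}(H)$, then $g(H)-1\ge h\,\Phi(\sigma)$.

*Proof.* All chains and homology groups have coefficients in the local system $\mathbb Q$ on $E$ on which meridians act by $-1$. This system is self-dual, so intersection numbers are defined. A meridian has zero homology in every degree.

Let the collar function $f$ realize $\sigma$. Choose $\theta_v\in(0,1)$ strictly between the sets $f(Z_v^{\rm in})$ and $f(Z_v^{\rm out})$.

For $0<\theta<1$ put $W_\theta=\{f\ge\theta\}$. Since $\partial E$ is a torus, $E$ is obtained from $W_\theta$ by adding a collar and $g(H)-1$ two-handles. Inclusions therefore identify all the groups $H_2(E,W_\theta)$ with one vector space $\mathcal H$ of dimension $g(H)-1$.

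We construct several *families*. Each has a threshold $\theta$, some 1-cycles in $\{f<\theta\}$, and equally many 2-chains with boundaries in $\{f>\theta\}$. Within each family, the matrix of intersection numbers will be nonsingular.

**A family for each vertex $v$ with $\sigma_v=-$.** The threshold is $\theta_v$. Let $I^+$ be the part of $N_v$ inside $\Sigma_v^{\rm out}$. It is a handlebody of genus $k_v+1$ with nontrivial coefficients, so $\dim H_1(I^+)=k_v$.

The graph $Z_v^{\rm in}$ carries $\pi_1I^+$, so it supports a basis of $H_1(I^+)$. These are the cycles.

The boundary of $I^+$ consists of $\Sigma_v^{\rm out}$ and meridional annuli. Hence
$$H_2(I^+,Z_v^{\rm out})\cong H_2(I^+,\Sigma_v^{\rm out})\cong H_2(I^+,\partial I^+).$$
Poincaré–Lefschetz duality gives $k_v$ dual chains in $I^+$ with boundaries on $Z_v^{\rm out}$.

**A family for each edge $uv$ of $G$ with $\sigma_u=\sigma_v=+$.** Name the ends so that $\theta_u\le\theta_v$. The threshold is $\theta_u$.

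A neighborhood of the flat band containing the bundle gives a tube $Q\times[0,1]\subset E$, where $Q$ is a disc with $2h+2$ holes in a row. The tube runs from $\Sigma_u^{\rm in}$ to $\Sigma_v^{\rm in}$ and meets each of $\Sigma_u^{\rm out}$ and $\Sigma_v^{\rm out}$ in one fibre. It misses the other blocks, and tubes of different edges are disjoint.

For $1\le j\le2h$, let $c_j\subset Q$ be the round curve enclosing holes $j$ and $j+1$. Its monodromy is trivial, so it defines a cycle.

Consecutive curves meet twice, with opposite geometric signs. The lens between the two points contains one hole, so the monodromy reverses one of these signs. Thus $c_j\cdot c_{j+1}=\pm2$, and all other products vanish apart from their transposes. This skew tridiagonal matrix has even size and Pfaffian $\pm2^h$, so it is nonsingular.

As cycles, take the copies of the $c_j$ in $\Sigma_u^{\rm out}$, and replace them by cycles on $Z_u^{\rm out}$ homologous to them in $\Sigma_u^{\rm out}$. They lie in $\{f<\theta_u\}$.

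As chains, take the annuli $c_j\times[0,1]$, and add chains in $\Sigma_u^{\rm in}\cup\Sigma_v^{\rm in}$ to move their boundaries onto $Z_u^{\rm in}\cup Z_v^{\rm in}$. These boundaries lie in $\{f>\theta_u\}$ because $\theta_u\le\theta_v$.

**Intersections.** For a positive vertex $u$, the surface $\Sigma_u^{\rm out}$ misses the boundaries of all the chains, and it misses all the added chains. So the adjustments just made change no intersection number. Before these adjustments, different families lie in disjoint tubes or handlebodies. Hence a cycle and a chain from different families have intersection number zero.

**Independence.** Suppose $\sum_i[\zeta_i]=0$ in $\mathcal H$, where $\zeta_i$ is a linear combination of the chains of family $i$ and not all coefficients vanish. Among the families with a nonzero coefficient, choose $i$ with the least threshold $\theta$.

All the chains involved have boundary in $W_\theta$, so their sum is zero in $H_2(E,W_\theta)$. The cycles of family $i$ miss $W_\theta$. They therefore have intersection number zero with the sum, and hence with $\zeta_i$. This contradicts nonsingularity. So all the chains together are independent in $\mathcal H$.

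Let $m_+$ and $m_-$ count the edges with both ends positive and both ends negative, and let $m_0$ count the remaining edges. Then
$$g(H)-1\ \ge\sum_{\sigma_v=-}k_v+2hm_+\ \ge\ h(m_0+2m_-+2m_+)=h\,\Phi(\sigma).\qquad∎$$

## 6. NP-hardness

An $r$-bridge position $J$ gives a genus $r$ Heegaard surface $H(J)$ of its exterior, by tubing the bridge sphere along the upper arcs. In particular $t(K)+1\le b(K)$.

*Proof of Theorem 1.* By (1), $b(K)<h(\Phi(G)+1)\le g_0$. So a minimal genus splitting of $E$ has a label, by Proposition 9. Proposition 10 gives $t(K)\ge h\Phi(G)$.

In particular $t(K)\ge2$, so $K$ is neither trivial nor a torus knot. By Lemma 7 and Thurston's theorem, $K$ is hyperbolic. ∎

*Proof of Corollary 2.* Let $M$ be the result of $2/q$ surgery on $K$, where $q=200g_0+1$. A triangulation of $M$ is computable in polynomial time from the diagram.

On the maximal cusp of $E$, every slope has length at least $1$, so the area is at least $\sqrt3/2$. The meridian has length at most $6$ by the 6-theorem. A slope meeting the meridian $j\ge1$ times therefore has length at least $j\sqrt3/12>j/7$.

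If $a/j$ meets $2/q$ once, then $|2j-qa|=1$, so $a\neq0$ and $|j|\ge100g_0$. Thus $2/q$ and all slopes meeting it once have length greater than $14g_0$. It follows that $M$ is hyperbolic. We have $g(M)\le t(K)+1\le g_0$, so (R3) gives $g(M)=t(K)+1$.

Let $x$ be any of $t(K)$, $b(K)$ and $g(M)$. Then
$$\lfloor x/h\rfloor=2m-\operatorname{maxcut}(G).$$
This proves NP-hardness, including for the decision problem "$x\le\ell$".

Put $c=\operatorname{maxcut}(G)$. Since $c\ge m/2$, we have $\Phi(G)\le3c$. If $x\le y\le1.01x$, then
$$0.97c-1.01\le 2m-y/h\le c.$$
For large $m$ this estimates $c$ within a factor $0.96>16/17$. Now apply (R4). ∎

## 7. PSPACE-hardness

### From Morse positions to bridge positions

A *birth* inserts a small cancelling maximum and minimum in a monotone arc. A *death* is the reverse move. A birth that takes a bridge position to a bridge position is a *perturbation*.

It is standard that perturbing $J$ stabilizes $H(J)$. The destabilizing pair consists of the new upper bridge disc and the frontier of a neighborhood of the new lower bridge disc.

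**Lemma 11.** To each Morse position $L$ of a knot with at most $r$ maxima one can assign a bridge isotopy class $\beta_r(L)$ of $r$-bridge positions, with these properties.

1. It is unchanged by isotopy through Morse positions, and by births and deaths that keep the number of maxima at most $r$.
2. $\beta_{r+1}(L)$ is a perturbation of $\beta_r(L)$.
3. For our knot, $\sigma\in\operatorname{Lab}(H(J))$ for a representative $J$ of $\beta_r(K_\sigma)$, identified with $K$ by the construction below.

*Proof.* Choose disjoint monotone arcs leading from the maxima to above all of $L$, and from the minima to below all of $L$, otherwise missing $L$. Drag the critical points along these arcs by thin fingers. Call the resulting bridge position $\beta(L)$.

Once the minima have been dragged down, the knot is already in bridge position, and dragging the maxima is a bridge isotopy. So, for fixed lower fingers, the class does not depend on the upper fingers. The symmetric statement also holds.

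Given two systems of fingers, make them thin and make the upper fingers of one miss the lower fingers of the other. Changing one half at a time shows that the class $\beta(L)$ is well defined.

Fingers persist under small isotopies, so the class is constant along an isotopy through Morse positions. A birth made away from the fingers changes $\beta(L)$ by a perturbation.

Any two births on a knot give positions isotopic through Morse positions: slide the small zigzag along the knot. It can pass a maximum because a zigzag on either side gives the same maximum–minimum–maximum pattern, and it passes a minimum in the same way. So perturbation is well defined on classes. Let $\beta_r(L)$ be $\beta(L)$ perturbed up to $r$ bridges. This proves (1) and (2).

In $K_\sigma$, the height $z$ has sign $\sigma_v$ at each $v$. Choose the fingers to miss the graphs $Z_v^{\rm in}$ and $Z_v^{\rm out}$. These graphs then lie in a slab between the minima and the maxima of $\beta(K_\sigma)$.

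Close up the horizontal planes of this slab far away to form nested spheres. Tube them along the upper arcs, with small radii that increase with height. This gives a collar function which, on the graphs, is an increasing function of $z$. So $\sigma\in\operatorname{Lab}(H(\beta(K_\sigma)))$, and Proposition 9(2) gives (3). ∎

A plat for $\beta_r(K_\sigma)$ is computable in time polynomial in $r$ and the size of $G$. In a diagram, drag the maxima up in front of everything and the minima down behind everything, and then perturb.

**Lemma 12.** Let $\sigma'$ be obtained from $\sigma$ by changing $\sigma_v$ from $+$ to $-$. If $r\ge b_\sigma+k_v+1$, then $\beta_r(K_\sigma)=\beta_r(K_{\sigma'})$.

*Proof.* We turn the tangle over by sliding it around a U-turn. All moves take place near $\Pi_v$.

1. Extend each of the $k_v+1$ caps as a finger that goes up, turns away from the axis, and comes down. Start with the cap farthest from the axis. Each finger costs one birth. We now have $2k_v+2$ parallel strands passing over nested maxima.
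2. Slide the braid over the U-turn, one crossing at a time. A crossing is a half twist in the thin band between two adjacent strands, and sliding it along that band creates no critical points.
3. Retract the cup over the U-turn along the band between its two legs. This is one death, and it leaves a cap. The tangle has now been rotated through $\pi$.
4. Lower the tangle. Then slide the remaining $2k_v$ nested maxima to the axis, innermost first. Each either stays there or cancels a minimum there.

We arrive at $K_{\sigma'}$, and the number of maxima never exceeds $b_\sigma+k_v+1$. Apply Lemma 11(1). ∎

### Proof of Theorem 3

Take an instance of (R5), with satisfying assignments $\alpha_0$ and $\omega_0$. Call it *positive* if they are connected, and *negative* otherwise.

**Step 1: marking the target.** Add variables $y_1,y_2,y_3,y_4$, with all four triples of them as clauses, and give them the values $1,1,0,0$. None of them can ever be flipped. Add variables $p,p'$ and the clauses

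- $\{p,p',y_1\}$;
- $\{p,x,y_1\}$ for every old variable $x$ with $\omega_0(x)=0$;
- $\{p',x,y_4\}$ for every old variable $x$ with $\omega_0(x)=1$.

Extend $\alpha_0$ to $\alpha$ by $(p,p')=(0,1)$. Extend $\omega_0$ to $\omega$ by $(p,p')=(1,0)$. Both satisfy the new formula.

While $(p,p')=(0,1)$, the new clauses do not restrict the old variables. At $\omega_0$ we may flip $p'$ and then $p$. Conversely, $p=1$ forces $p'=0$, and so forces the old variables to equal $\omega_0$. Therefore:

- in a positive instance, $\alpha$ is connected to $\omega$;
- in a negative instance, every assignment connected to $\alpha$ has $p=y_4=0$.

**Step 2: the graph.** Let $c$ be the number of clauses of the new formula, and put $R=8c+3$. The graph $G$ has $R$ vertices, called *copies*, for each variable. For each clause, add a complete tripartite graph on the copies of its three variables. Add one further edge $e$ between the first copies of $p$ and $y_4$.

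The maximum degree $\Delta$ is at most $2cR+1$, so
$$\Delta+3\le R^2/4. \tag{3}$$

Identify $+$ with $1$ and $-$ with $0$. Given a signing $\rho$, a *selection* is an assignment obtained by choosing one copy of each variable. Let $\pi_j(\rho)$ be the probability that a uniformly random choice of copies violates the $j$th clause.

A triangle has three uncut edges if its signs are all equal, and one otherwise. So, with $\Phi_0=m+cR^2$,
$$\Phi(\rho)=\Phi_0+2R^2\sum_j\pi_j(\rho)+\begin{cases}1&\text{if $e$ is uncut,}\\0&\text{otherwise.}\end{cases} \tag{4}$$

Since $R$ is odd, $\rho$ has a *majority assignment*. If this violates the $j$th clause, then $\pi_j(\rho)>1/8$. By (3) and (4),
$$\Phi(\rho)\le\Phi_0+\Delta+3\quad\Longrightarrow\quad\text{the majority assignment of $\rho$ is satisfying.} \tag{5}$$

Let $\sigma$ and $\tau$ give every copy the value of its variable under $\alpha$ and $\omega$ respectively. Then $\Phi(\sigma)=\Phi_0+1$ and $\Phi(\tau)=\Phi_0$.

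Construct the hyperbolic knot $K$ from $G$, and put
$$r=h(\Phi_0+\Delta+3),\qquad \ell=b_\tau,\qquad J=\beta_r(K_\sigma),\qquad J'=\beta_r(K_\tau).$$
Since $\Phi_0\le2m$ and $\Delta\le m$, we have $r\le g_0$. By (1), $\ell<h(\Phi_0+1)$. The plats $J,J'$ and their triangulated splittings are computable in polynomial time. By Lemma 11(2), $H(J')$ is obtained by stabilizing a splitting of genus $\ell$.

**Step 3: positive instances.** Follow a path from $\alpha$ to $\omega$, flipping the copies of each flipped variable one at a time. At every signing $\rho$ on the way, all selections are satisfying. So $\Phi(\rho)\le\Phi_0+1$, and $b_\rho<h(\Phi_0+2)$ by (1). Also
$$k_v+1\le(h+1)\Delta+3\le h(\Delta+1).$$
Hence Lemma 12 applies to every flip, and $J$ is bridge isotopic to $J'$.

It follows that a homeomorphism carries $H(J)$ to $H(J')$, and that $H(J)$ is obtained by stabilizing a splitting of genus $\ell$. All three questions have answer yes.

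**Step 4: negative instances.** Suppose that $H=H(J)$ is obtained by stabilizing a splitting $H''$ of genus at most $\ell$. By Propositions 9 and 10, there is a signing
$$\rho\in\operatorname{Lab}(H'')\subset\operatorname{Lab}(H)\quad\text{with}\quad\Phi(\rho)\le\Phi_0.$$
By (4), every selection of $\rho$ is satisfying, and $e$ is cut.

By Lemma 11(3), $\sigma\in\operatorname{Lab}(H)$. By Proposition 9(1), a path of adjacent signings in $\operatorname{Lab}(H)$ joins $\sigma$ to $\rho$. Along this path, Proposition 10 gives $\Phi<r/h=\Phi_0+\Delta+3$.

By (5), all the majority assignments along the path are satisfying. Consecutive ones differ in at most one variable. So $\alpha$ is connected to the majority assignment of $\rho$.

The selections of $\rho$ form a subcube of satisfying assignments that contains this majority assignment. So $\alpha$ is also connected to the selection of first copies. That selection has $p\ne y_4$, because $e$ is cut. This contradicts Step 1.

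Thus $H(J)$ is not obtained by stabilizing any splitting of genus at most $\ell$. Since $H(J')$ is, no homeomorphism carries one to the other, and $J$ and $J'$ are not bridge isotopic. All three questions have answer no. ∎
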